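# The quantum mean-field limit uniformly in ħ: optimal rates and Coulomb interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $N$-body Schrödinger dynamics converges to the Hartree dynamics at the optimal rate $1/N$, uniformly in $\hbar$, for all times and all product initial states, when $\hat w$ has three moments. With $s\in[2,3]$ moments the sharp rate is $N^{-(s-1)/2}$, and for $s<2$ uniform convergence can fail. For semiclassically smooth mixed states we prove convergence in trace norm, uniformly in $\hbar$, for all uniformly locally square-integrable forces and for the two-dimensional Coulomb potential. We also treat the three-dimensional Coulomb potential, without cutoff, when $\hbar\gtrsim N^{-1/3}$.

## 1. Results

Let $w$ be real and even on $\mathbb R^d$, let $p=-i\hbar\nabla$, and put
$$H_N=\sum_{i=1}^N\frac{p_i^2}{2}+\frac1N\sum_{i<j}w(x_i-x_j),\qquad \Gamma_N(t)=e^{-itH_N/\hbar}\gamma_0^{\otimes N}e^{itH_N/\hbar}.$$
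Here $\gamma_0$ is a density operator on $L^2(\mathbb R^d)$. Rank-one $\gamma_0$ gives the usual bosonic product states. We compare the $k$-particle marginal $\Gamma_N^{(k)}(t)$ with $\gamma_t^{\otimes k}$, where
$$i\hbar\partial_t\gamma_t=[p^2/2+V_t,\gamma_t],\qquad V_t=w*\rho_t,\qquad \rho_t(x)=\gamma_t(x,x).$$

### 1.1 Previous results

At fixed $\hbar$, the rate $1/N$ is known for bounded [ES] and Coulomb [CLS] potentials, with constants that blow up as $\hbar\to0$. The following estimates are uniform in $\hbar$, all in weak topologies.

- Fröhlich, Graffi and Schwarz [FGS] treat analytic $w$. Their error is $O(1/N)+O(e^{-1/\sqrt{\|w\|_\infty t}})$, which does not tend to zero.
- Golse, Paul and Pulvirenti [GPP] obtain $O(1/N)$ for short times, analytic $w$ and analytic data.
- For Lipschitz forces and Toeplitz data, [GPP] obtains $(\log\log N)^{-1/2}$, building on [GMP]. Guo, Liang and Wang [GLW] obtain $(\log N)^{-1/4}$ under further assumptions on the data.
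- Golse and Paul [GP1] obtain $O(N^{-1/2})$ for all times and sufficiently smooth $w$.

For singular potentials, joint limits $N\to\infty$, $\hbar\to0$ are known for monokinetic data with repulsive Coulomb interaction [GP2]. They are also known for fermionic mixed states with $w=|x|^{-a}$, $a<1/2$, $d=3$ and $N^{-1/2}\ll\hbar\lesssim N^{-1/3}$ [ChLS].

In classical mechanics, Bresch, Duerinckx and Jabin [BDJ] treat $L^2_{\rm loc}$ forces. Duerinckx and Jabin [DJ] go somewhat further and include the two-dimensional Coulomb force, with narrow convergence of marginals and no rate. Nam and Nguyen [NN] treat stronger singularities with a vanishing noise. I know of no $\hbar$-uniform result for unbounded forces.

### 1.2 Arbitrary states

In this subsection and in Section 2, $|\cdot|$ on vectors is the $\ell^1$ norm and $\|\cdot\|$ is the operator norm.

For $\zeta=(a,b)$, let $\tau_\zeta$ be the unitary conjugation sending $(x,p)$ to $(x+a,p+b)$. Write $B\in\mathcal C^j$ if $B$ is bounded and $\zeta\mapsto\tau_\zeta B$ is strongly $C^j$. Denote its partial derivatives at $0$ by $\partial_\nu B$, and set
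$$|B|_1=\sum_\nu\|\partial_\nu B\|,\qquad |B|_2=\sum_{\nu,\nu'}\|\partial_\nu\partial_{\nu'}B\|.$$
On a Weyl quantization, $\partial_\nu$ differentiates the symbol.

**Theorem 1.** *Let $w(x)=\int e^{i\xi\cdot x}d\mu(\xi)$ with $\mu$ a finite real even measure. Put $M_s=\int|\xi|^sd|\mu|$ and assume $M_2<\infty$. There is $C$, depending only on upper bounds for $M_1,M_2$, such that for all $\hbar>0$, $t\ge0$, $N\ge k$, all $\gamma_0$ and all $k$-particle $A\in\mathcal C^2$,*
$$\big|\operatorname{Tr}A\big(\Gamma_N^{(k)}(t)-\gamma_t^{\otimes k}\big)\big|\le Ce^{Ct}\Big(\frac{k|A|_1+|A|_2}{N}+|A|_1\int\min\Big\{\frac{|\xi|^3}{N},|\xi|\Big\}d|\mu|\Big).$$
*The last integral is at most $M_sN^{-(s-1)/2}$ for $2\le s\le3$.*

For $A=e^{i\zeta\cdot(x,p)}$ we have $|A|_j=|\zeta|^j$. Thus, if $M_3<\infty$, the Fourier transforms of the two Wigner functions differ by at most
$$Ce^{Ct}\big((k+M_3)|\zeta|+|\zeta|^2\big)/N.$$
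This removes both the remainder and the analyticity assumption from the uniform theorem of [FGS].

The exponents are sharp. Let $E_N(w,A)$ be the supremum of the left side in Theorem 1, at $t=1/2$, over $\hbar\le1$ and rank-one $\gamma_0$.

**Proposition 2.** *Let $d=1$. Each statement holds for some multiplication operator $a\in C_c^\infty$, some $c>0$ and all large $N$.*

1. *There is $w\in C_c^\infty$ with $E_N(w,a)\ge c/N$.*
2. *For $2\le s\le3$ there are $w_N\in C_c^\infty$, with $M_0+M_s$ bounded, such that $E_N(w_N,a)\ge cN^{-(s-1)/2}$.*
3. *For $1\le s<2$ there is $w\in C_c^1$ with $M_s<\infty$ and $E_N(w,a)+E_N(w,a\otimes a)\ge c$.*

### 1.3 Singular potentials

By Proposition 2(3), singular potentials require an assumption on the state. Identify a Hilbert–Schmidt operator $S$ isometrically with
$$\varphi(z)=\hbar^{d/2}S(q+\hbar\eta/2,\,q-\hbar\eta/2),\qquad z=(q,\eta),\qquad\varphi\in\mathfrak h=L^2(\mathbb R^{2d}).\tag{1.1}$$
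Write $\gamma_0=S_0^2$ with $S_0=S_0^*$. Evolve $S_t$ by the Hartree propagator, so that $\gamma_t=S_t^2$. Fix $T>0$ and $I\subset(0,1]$, and assume:

**(R)** *The functions $\varphi_t^\hbar$ associated with $S_t$, for $t\in[0,T]$ and $\hbar\in I$, form a bounded subset of the Schwartz space $\mathcal S$.*

Lemma 5 shows that (R) holds with $I=(0,1]$ and some $T>0$ whenever it holds at $t=0$. An example is $\gamma_0=(2\pi\hbar)^d\operatorname{Op}_\hbar(b)^2$, for any real $b\in\mathcal S$ with $\int b^2=1$. In this example, with $I=(0,\hbar_0(T)]$, one can take any $T$ within the lifespan of the smooth Vlasov solution with datum $b^2$. For Coulomb potentials in $d=2,3$ and $b\in C_c^\infty$, every $T$ is therefore allowed [UO, Pf].

Let $\|\cdot\|_{L^r_{ul}}$ be the supremum of the $L^r$ norms over unit cubes. Fix a smooth radial mollifier supported in the unit ball, and let $w^\ell$ be the mollification of $w$ at scale $\ell$. Below, $H_N$ is any self-adjoint extension of the operator defined on $\mathcal S$. Constants depend only on $d,w,T$ and the bounds in (R).

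**Theorem 3.** *Assume (R). The following hold for all $\hbar\in I$, $t\le T$ and $N\ge k$.*

*(a) Let $w\in H^1_{\rm loc}$ and $\nabla w\in L^2_{ul}$. With $\ell=N^{-1/(100d)}$,*
$$\|\Gamma_N^{(k)}(t)-\gamma_t^{\otimes k}\|_{\rm tr}\le C\Big(\|\langle x\rangle^{-d}\nabla(w-w^\ell)\|_{L^2}+\ell+\sqrt{k/N}\Big).$$

*(b) Let $d=2$ and $w=\pm\log|x|$. For an absolute constant $c>0$,*
$$\|\Gamma_N^{(k)}(t)-\gamma_t^{\otimes k}\|_{\rm tr}\le C\Big(N^{-c}+e^{C\sqrt{\log N}}\sqrt{k/N}\Big).$$

For fixed $k$, the bound in (a) tends to zero because $\langle x\rangle^{-d}\nabla w\in L^2$. It decays like a power of $N$ for bounded Hölder forces and for $w=\pm|x|^{-a}$ with $0<a<d/2-1$.

**Theorem 4.** *Let $d=3$ and $w=\pm1/|x|$, and assume (R). There are $C,c>0$ such that, for $\hbar\in I$, $N\ge k$ and $t\le\min\{T,cN\hbar^3\}$,*
$$\|\Gamma_N^{(k)}(t)-\gamma_t^{\otimes k}\|_{\rm tr}\le C\sqrt k\,\Big((N\hbar)^{-1/2}+e^{-cN\hbar^2}\Big).$$

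Together with Lemma 5, these theorems derive the Vlasov–Poisson equation from the $N$-body Schrödinger equation without cutoff. In $d=2$ this holds along every sequence $N\to\infty$, $\hbar\to0$. In $d=3$ it holds when also $N\hbar^3\to\infty$, and on a fixed short interval when $\hbar=N^{-1/3}$.

Theorem 4 does not give uniformity over all $\hbar$. Also, (R) forces $\gamma_0$ to be mixed for small $\hbar$. Such states describe distinguishable particles, or bosons with an unobserved internal degree of freedom.

**Sources of the methods.** Section 2 is a semiclassical form of the commutator approach of [ES], combined with a removal of single particles in the spirit of the Glauber calculus of [Du]. Sections 5–7 use purification, as in [ChLS, LW], and the excitation representation of [LNS]. Theorem 3 follows Hepp's strategy [He] of estimating errors on a trial state, here built from the Bogoliubov dynamics of [MPP]. Its corrector rests on velocity averaging [GLPS], which is also the mechanism in [DJ]. Theorem 4 uses a variant of Pickl's counting method [Pi].

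## 2. Proof of Theorem 1

Let $\mu'$ be the restriction of $\mu$ to $|\xi|\le\sqrt N$, and let $w'$ be the corresponding potential. Put
$$M'=\int|\xi|^3d|\mu'|,\qquad M''=\int|\xi|\,d|\mu-\mu'|.$$
The integral in the theorem equals $M'/N+M''$. Let $w'_{ij}=w'(x_i-x_j)$ and $W=N^{-1}\sum_{i<j}w'_{ij}$. Let $B(t)=\alpha_tB$ be the Heisenberg evolution under $\sum p_i^2/2+W$.

**Step 1: commutators.** Since $e^{-i\xi\cdot x}Be^{i\xi\cdot x}=\tau_{(0,\hbar\xi)}B$, we have
$$\hbar^{-1}\|[e^{i\xi\cdot x},B]\|\le\|\xi\cdot\partial_pB\|.\tag{2.1}$$
Insert the Fourier representation of $w'_{ij}$. Each particle belongs to fewer than $N$ pairs, so
$$\frac1{N\hbar}\sum_{i<j}\sum_{\nu_1,\dots,\nu_l}\|[\partial_{\nu_1}\cdots\partial_{\nu_l}w'_{ij},B]\|\le c_l|B|_1,\qquad(c_0,c_1,c_2)=(M_1,2M_2,4M').\tag{2.2}$$

**Step 2: propagation of derivatives.** The free evolution $\alpha^0_t$ satisfies $\partial_x\alpha_t^0=\alpha_t^0\partial_x$ and $\partial_p\alpha_t^0=\alpha_t^0(\partial_p+t\partial_x)$. Also $W\in\mathcal C^2$. At fixed $N$ and $\hbar$, the Dyson series therefore shows that $\alpha_t$ preserves $\mathcal C^1$ and $\mathcal C^2$, with locally bounded norms. Differentiating Duhamel's equation gives, for each coordinate,
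$$\begin{aligned}\partial_{p_\nu}B(t)&=\alpha_t\partial_{p_\nu}B+\int_0^t\alpha_{t-s}\,\partial_{x_\nu}B(s)\,ds,\\ \partial_{x_\nu}B(t)&=\alpha_t\partial_{x_\nu}B+\frac i\hbar\int_0^t\alpha_{t-s}[\partial_{x_\nu}W,B(s)]\,ds.\end{aligned}\tag{2.3}$$
Let $\lambda=1+2M_2$. Summing norms and using (2.2) and Gronwall's lemma yields
$$|B(t)|_1\le e^{\lambda t}|B|_1.\tag{2.4}$$
Now apply $|\cdot|_1$ to (2.3) and sum. By (2.4), the Leibniz rule and (2.2),
$$|B(t)|_2\le e^{\lambda t}|B|_2+\int_0^te^{\lambda(t-s)}\big(\lambda|B(s)|_2+4M'|B(s)|_1\big)ds.$$
Hence
$$|B(t)|_2\le e^{2\lambda t}\big(|B|_2+4M't|B|_1\big).\tag{2.5}$$
These estimates remain true if some pair interactions are deleted.

**Step 3: removing one particle.** Let $A$ act on particles $1,\dots,k$. For $i>k$, let $\alpha^{(i)}$ be the evolution with $W_i=N^{-1}\sum_{j\ne i}w'_{ij}$ deleted, and put
$$R_i(t)=A(t)-\alpha_t^{(i)}A=\frac i\hbar\int_0^t\alpha^{(i)}_{t-s}[W_i,A(s)]\,ds.$$
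For $i\le k$, put $R_i(t)=A(t)$. In both cases $A(t)-R_i(t)$ acts trivially on particle $i$. By (2.2),
$$\hbar^{-1}\sum_i|[W_i,B]|_1\le4M_2|B|_1+2M_1|B|_2.$$
Using (2.4) for $\alpha^{(i)}$, and (2.4)–(2.5) for $A(s)$, we obtain
$$\sum_{i=1}^N|R_i(t)|_1\le Ce^{Ct}\big((k+M')|A|_1+|A|_2\big).\tag{2.6}$$

**Step 4: comparison with the product state.** Let $\omega_s$ denote expectation in $\gamma_s^{\otimes N}$. Duhamel's formula for bounded perturbations gives
$$\omega_0(A(t))-\omega_t(A)=\frac i\hbar\int_0^t\omega_s\Big(\Big[W-\sum_iV_s(x_i),A(t-s)\Big]\Big)ds.\tag{2.7}$$
Put $e_i=e^{i\xi\cdot x_i}-\operatorname{Tr}(\gamma_se^{i\xi\cdot x})$. Up to an additive constant,
$$W-\sum_iV_s(x_i)=\frac1{2N}\sum_{i\ne j}\int e_ie_j^*\,d\mu'-\frac1N\sum_i(w'*\rho_s)(x_i)-\sum_i((w-w')*\rho_s)(x_i).$$
Write $B=A(t-s)$ and $R_i=R_i(t-s)$. By (2.1), the last two sums contribute at most $(M_1/N+M'')|B|_1$ to the integrand in (2.7).

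For $i\ne j$, the operator $[e_j^*,B-R_i]$ acts trivially on particle $i$, and $e_i$ has mean zero. The same holds with the roles of $i$ and $j$ exchanged. Therefore
$$\omega_s([e_ie_j^*,B])=\omega_s(e_i[e_j^*,R_i])+\omega_s([e_i,R_j]e_j^*).$$
By (2.1) and $\|e_i\|\le2$, the first sum contributes at most $2M_1N^{-1}\sum_i|R_i|_1$.

Finally, Duhamel's formula and (2.1) show that the evolution of $A$ under $H_N$ differs from $A(t)$ in norm by at most $M''\int_0^t|A(s)|_1ds$. Inserting (2.4) and (2.6) proves the theorem. ∎

## 3. Proof of Proposition 2

We use the following facts at fixed $N$, for initial states with bounded second moments in $x$ and $p$.

- For $w\in C^1_c$, the Wigner functions of $\Gamma_N(t)$ converge along a subsequence $\hbar\to0$ to a weakly continuous probability solution of the Liouville equation [LP, Théorème IV.1]. Such a solution is a superposition of Newtonian trajectories [AGS, Theorem 8.2.1].
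- For $w\in C_c^\infty$, the Wigner function of $\gamma_t$ converges to the unique measure solution of the Vlasov equation [LP, Théorème IV.2].

Take as initial wave function the normalized sum of four identical real Gaussians of width $\sqrt\hbar$, centred at $-10,0,10,40$. In the limit, the particles start at rest and choose independently and uniformly among these four sites. Let $\mathcal I_y$ be the set of particles starting at $y$.

Choose $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Let $w$ be the even, compactly supported function with
$$-w'(x)=\chi(x-10)+\chi(x-40)F(x-40)\qquad(x\ge0).$$
Here $F$ is continuous, $F(0)=0$, and $|F|\le2$ on $[-2,2]$. Up to time $1/2$, each particle moves by at most $1/4$. For $i\in\mathcal I_0$ and $j\in\mathcal I_{40}$, put $u_{ij}=x_j-x_i-40$. With $\varepsilon=(|\mathcal I_{10}|-|\mathcal I_{-10}|)/N$, Newton's equations give
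$$\ddot x_j=\frac1N\sum_{i'\in\mathcal I_0}F(u_{i'j}),\qquad\ddot u_{ij}=\varepsilon+\ddot x_j+\frac1N\sum_{j'\in\mathcal I_{40}}F(u_{ij'}).$$
With probability tending to one, every site has at least $N/8$ particles. The lower bounds below are taken on this event.

**Parts 1 and 2.** Let $F(u)=\delta^{s-1}(1-\cos(u/\delta))$, with $\delta=1$ in part 1 and $\delta=N^{-1/2}$ in part 2. Then $M_0+M_s$ is bounded. Take $a(x)=(x-40)\chi(x-40)$.

In the Vlasov solution $\varepsilon=0$, the mass at $40$ does not move, and $a$ has mean zero. In the particle system $a(x_j)\ge0$ for every $j$, since $F\ge0$.

By the central limit theorem, $1\le\sqrt N\varepsilon\le2$ with probability bounded below. In that case $\varepsilon t^2/2\le u_{ij}\le\delta/2$ for $t\le1/2$; in part 2 the upper bound follows from $\ddot u_{ij}\le4\delta$. Thus $F(u_{ij})\ge c\delta^{s-3}t^4/N$. The mean of $a$ at time $1/2$ is therefore at least $c\delta^{s-3}/N$, as claimed.

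**Part 3.** Let $F(u)=\operatorname{sgn}(u)|u|^\beta$ with $s-1<\beta<1$. Then $|\hat w(\xi)|\lesssim\langle\xi\rangle^{-2-\beta}$, so $M_s<\infty$.

If $\varepsilon>0$, every solution satisfies $u_{ij}\ge\varepsilon t^2/2$. With $m=2/(1-\beta)>2$, the number $\theta=\inf_{i,j,\,0<t\le1/2}u_{ij}(t)/t^m$ is therefore positive. Integrating $\ddot u_{ij}\ge\theta^\beta t^{m-2}/4$ gives $\theta^{1-\beta}\ge1/(4m(m-1))$. So all particles in $\mathcal I_{40}$ move right by at least some $c_\beta>0$ independent of $N$. If $\varepsilon<0$, they all move left by at least $c_\beta$.

Choose $a\in C_c^\infty(38,42)$ with $a(40+u)=\operatorname{sgn}u$ for $c_\beta\le|u|\le1$. Then $N^{-1}\sum a(x_j)$ converges in law to $\pm1/4$ with equal probabilities. Hence $\mathbb E\,a(x_1)\to0$, while $\mathbb E\,a(x_1)a(x_2)\to1/16$. In a state $\gamma^{\otimes2}$ the second expectation is the square of the first, so the two errors cannot both be small. ∎

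## 4. The Hartree flow

From now on, $\|\cdot\|$ is the $L^2$ norm, equivalently the Hilbert–Schmidt norm. Implicit constants are independent of $N$ and $\hbar$.

Under (1.1), $\hbar^{-1}[p^2/2,\cdot\,]$ becomes $K=-\nabla_q\cdot\nabla_\eta$. Likewise $\hbar^{-1}[f(x),\cdot\,]$ becomes multiplication by
$$Df(z)=\frac{f(q+\hbar\eta/2)-f(q-\hbar\eta/2)}{\hbar}=\int_{-1/2}^{1/2}\eta\cdot\nabla f(q+\theta\hbar\eta)\,d\theta.\tag{4.1}$$
The Hartree equation for $S_t$ reads
$$i\partial_t\varphi=h\varphi,\qquad h=K+DV,\qquad V=w*\rho,\qquad\rho(x)=\int|\varphi(x-\hbar\eta/2,\eta)|^2d\eta.\tag{4.2}$$
Let $b_t$ be the unitary Fourier transform of $\varphi_t$ in $\eta$. The Wigner function of $\gamma_t$ is the Moyal square of $b_t$. Equation (4.2) also makes sense at $\hbar=0$, where it transports $b_t$ along the Vlasov flow of $b_t^2$.

Put $\|\psi\|_{\Sigma^m}^2=\sum_{|\alpha|+|\beta|\le m}\|z^\alpha\partial^\beta\psi\|^2$.

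**Lemma 5.** *Let $\nabla w\in L^1_{ul}$, and let $(\varphi_0^\hbar)_{\hbar\le1}$ be bounded in $\mathcal S$.*

1. *Assumption (R) holds with $I=(0,1]$ for some $T>0$.*
2. *Suppose $\varphi_0^\hbar\to\varphi_0^0$, and (4.2) at $\hbar=0$ has a solution $\varphi^0_t$ bounded in $\mathcal S$ on $[0,T]$. Then (R) holds on $[0,T]$ for some $I=(0,\hbar_0]$, and $\varphi_t^\hbar\to\varphi_t^0$ in $\mathcal S$.*
3. *Under (R), $\nabla V$ and all its derivatives are bounded, and $\partial_t\varphi$ is bounded in $\mathcal S$. The propagator $u_t$ of $h$ and its inverse are bounded on every $\Sigma^m$. All these bounds are uniform in $t$ and $\hbar$.*

*Proof.* Young's and Sobolev's inequalities on unit cubes give $\|\nabla w*(fg)\|_{L^2_{ul}}\lesssim\|f\|\,\|g\|_{H^d}$. Apply this for each $\eta$ in the formula for $\rho$. By the Leibniz rule,
$$a_j:=\max_{|\alpha|\le j}\|\partial^\alpha\nabla V\|_{L^2_{ul}}\lesssim\|\varphi\|_{\Sigma^j}\|\varphi\|_{\Sigma^{\lfloor j/2\rfloor+d}},\qquad\|\nabla V\|_{W^{j,\infty}}\lesssim a_{j+d}.$$

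Commuting a monomial $z^\alpha\partial^\beta$ with $K$ does not raise its degree. By (4.1), a derivative of $DV$ of order $j\ge1$ is bounded by $C\langle\eta\rangle$ times a sum of averages in $\theta$ of $|\partial^\alpha\nabla V(q+\theta\hbar\eta)|$, with $|\alpha|\le j$. Thus a solution of $i\partial_t\psi=h\psi$ satisfies
$$\Big|\frac d{dt}\|\psi\|_{\Sigma^m}\Big|\lesssim\|\psi\|_{\Sigma^m}+\sum_{j=1}^m\min\big\{a_{j+d}\|\psi\|_{\Sigma^{m-j+1}},\ a_j\|\psi\|_{\Sigma^{m-j+1+d}}\big\}.$$
This proves part 3.

For $m\ge2d+2$, use the first entry of the minimum when $j\le d+1$, and the second otherwise. We obtain
$$\frac d{dt}\|\varphi\|_{\Sigma^m}\le C_m\big(1+\|\varphi\|^2_{\Sigma^{m-1}}\big)\|\varphi\|_{\Sigma^m}.\tag{4.3}$$
On bounded sets of $\Sigma^{d+1}$, the same product estimate gives $\|(DV[\varphi]-DV[\tilde\varphi])\psi\|\lesssim\|\varphi-\tilde\varphi\|$.

Now iterate, solving the linear equation with the potential of the previous iterate. The iterates are bounded in $\Sigma^{2d+2}$ and converge in $L^2$, on an interval independent of $\hbar$. The higher estimates are linear in the top norm, so they hold on the same interval by induction. This proves part 1.

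For part 2, consider the maximal subinterval of $[0,T]$ starting at $0$ on which $\|\varphi_t^\hbar-\varphi_t^0\|_{\Sigma^{2d+2}}\le1$. There (4.3) bounds all norms uniformly. Since $\varphi^0$ solves the $\hbar$-equation up to $O(\hbar)$ in $L^2$, the difference estimate gives $\|\varphi_t^\hbar-\varphi_t^0\|\lesssim\|\varphi_0^\hbar-\varphi_0^0\|+\hbar$. By interpolation the difference tends to zero in every $\Sigma^m$. Hence the interval is $[0,T]$ for small $\hbar$. ∎

## 5. Purification and excitations

Assume (R). Apply (1.1) in each particle, so that $\Theta\in\mathfrak h^{\otimes N}$ is also a Hilbert–Schmidt operator on $L^2(\mathbb R^{dN})$. Products such as $\Theta\Theta^*$ are operator products. The map $\hbar^{-1}[H_N,\cdot\,]$ becomes $\mathbf h+\mathbf W[w]$, where $\mathbf h=\sum_jh_j$ and, for real even $f$,
$$\mathbf W[f]=\frac1N\sum_{i<j}Df(z_i-z_j)-\sum_iU(z_i),\qquad U=D(f*\rho).$$

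Since $|S(x,y)|=|S(y,x)|$, we have $U=Df*|\varphi|^2$ and $\int U|\varphi|^2=0$. Set $\tilde U(z,z')=Df(z-z')-U(z)-U(z')$. Then
$$\mathbf W[f]=\frac1N\sum_{i<j}\tilde U_{ij}-\frac1N\sum_iU_i,\qquad\int\tilde U(z,z')|\varphi(z')|^2dz'=0.\tag{5.1}$$

Let $\Pi=|\varphi\rangle\langle\varphi|$, $Q=1-\Pi$ and $\mathcal N=\sum_iQ_i$. All $N$-particle vectors below are symmetric. Their excitation components are
$$\Theta_n=\binom Nn^{1/2}\big(Q^{\otimes n}\otimes\langle\varphi|^{\otimes(N-n)}\big)\Theta,\qquad0\le n\le N.$$
We have $\|\Theta\|^2=\sum_n\|\Theta_n\|^2$ and $(\mathcal N\Theta)_n=n\Theta_n$. If $\|\Theta\|=1$, then
$$\|(\Theta\Theta^*)^{(k)}-\gamma^{\otimes k}\|_{\rm tr}\le3\big(k\langle\Theta,\mathcal N\Theta\rangle/N\big)^{1/2}.\tag{5.2}$$
Indeed, $\Theta'=\Pi_1\cdots\Pi_k\Theta$ satisfies $\|\Theta-\Theta'\|^2=1-\|\Theta'\|^2\le k\langle\Theta,\mathcal N\Theta\rangle/N$, and $(\Theta'\Theta'^*)^{(k)}=\|\Theta'\|^2\gamma^{\otimes k}$.

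**Quadratic operators.** Let $\kappa=(\kappa^+,\kappa^-)$ be a pair of $L^2$ kernels, with $\kappa^+$ symmetric. Regard $\kappa^-$ as an operator on $\mathfrak h$. Define
$$\mathbf B(\kappa)=\mathbf C+\mathbf C^*+\frac1N\sum_{i\ne j}(Q\kappa^-Q)_i\Pi_j,\qquad\mathbf C=\frac1N\sum_{i<j}\big(|Q^{\otimes2}\kappa^+\rangle\langle\varphi^{\otimes2}|\big)_{ij}.$$
This is real-linear in $\kappa$, and self-adjoint if $\kappa^-$ is. The last term of $\mathbf B$ acts on $\Theta_n$ as $(1-n/N)\sum_{i\le n}(Q\kappa^-Q)_i$. With $\operatorname{Sym}$ the symmetrizing projection,
$$(\mathbf C\Theta)_{n+2}=\frac{\sqrt{(N-n)(N-n-1)(n+1)(n+2)}}{2N}\operatorname{Sym}(\Theta_n\otimes Q^{\otimes2}\kappa^+).\tag{5.3}$$
Consequently
$$\|(\mathcal N+1)^m\mathbf B(\kappa)\Theta\|\le C_m\|\kappa\|\,\|(\mathcal N+1)^{m+1}\Theta\|.\tag{5.4}$$
Since $i\partial_t\varphi=h\varphi$ and $h$ is real and symmetric, time-dependent Schwartz kernels satisfy
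$$\partial_t\mathbf B(\kappa)+i[\mathbf h,\mathbf B(\kappa)]=\mathbf B(\mathcal D\kappa),\qquad(\mathcal D\kappa)^\pm=\big(\partial_t+i(h_1\pm h_2)\big)\kappa^\pm.\tag{5.5}$$
Likewise $\partial_t\mathcal N+i[\mathbf h,\mathcal N]=0$.

**Decomposition of the interaction.** Insert $1=\Pi+Q$ on both sides of each term in (5.1), for each particle involved. Since $\Pi_i\tilde U_{ij}\Pi_i=0$ and $\Pi U\Pi=0$, we get
$$\mathbf W[f]=\mathbf B(\kappa[f])+\mathbf R[f],\qquad\mathbf R[f]=\mathbf T+\mathbf T^*+\mathbf M,$$
where
$$\begin{gathered}\kappa^+[f]=Df(z_1-z_2)\varphi(z_1)\varphi(z_2),\qquad\kappa^-[f]=Df(z_1-z_2)\varphi(z_1)\overline{\varphi(z_2)},\\ \mathbf T=\frac1N\sum_{i\ne j}Q_iQ_j\tilde U_{ij}Q_i\Pi_j-\frac1N\sum_iQ_iU_i\Pi_i,\\ \mathbf M=\frac1N\sum_{i<j}Q_iQ_j\tilde U_{ij}Q_iQ_j-\frac1N\sum_iQ_iU_iQ_i.\end{gathered}$$
The operator $\mathbf M$ preserves $n$, while
$$(\mathbf T\Theta)_{n+1}=\frac{\sqrt{(N-n)(n+1)}}{N}\operatorname{Sym}Q^{\otimes(n+1)}\Big[\big(n\tilde U(z_1,z_{n+1})-U(z_{n+1})\big)\,\Theta_n\otimes\varphi\Big].$$
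Put $G_f=(|Df|^2*|\varphi|^2)^{1/2}$, so that $|U|\le G_f$. Integrating in the last variable, and using Cauchy–Schwarz for the adjoint, gives
$$\|(\mathbf T\Theta)_{n+1}\|+\|(\mathbf T^*\Theta)_{n-1}\|\lesssim\frac{(n+1)^{3/2}}{\sqrt N}\Big(\|G_f(z_1)\Theta_n\|+\|G_f\varphi\|\,\|\Theta_n\|\Big).\tag{5.6}$$
The first term in parentheses is omitted when $n=0$.

Fix $s\in[0,d]$ and let $J=\langle\eta\rangle\langle\nabla_q\rangle^s$. Let $\Lambda(f)$ be the norm of multiplication by $|\nabla f|$ from $H^s(\mathbb R^d)$ to $L^2$. Put
$$\|\Theta\|_*^2=|\Theta_0|^2+\sum_{n\ge1}n^4\|J_1\Theta_n\|^2.$$

**Lemma 6.** *We have $\|J_1\Theta\|\lesssim\|\Theta\|_*$ and $\|\mathbf R[f]\Theta\|\lesssim N^{-1/2}\Lambda(f)\|\Theta\|_*$.*

*Proof.* The first bound follows from $\|J_1\Pi_1\Theta\|\le\|J\varphi\|\|\Theta\|$ and $\|J_1Q_1\Theta\|^2=\sum_n(n/N)\|J_1\Theta_n\|^2$.

Testing on bump functions gives $\|\nabla f\|_{L^2_{ul}}\lesssim\Lambda(f)$. By (4.1) and (R), $G_f\lesssim\Lambda(f)\langle\eta\rangle$, so (5.6) controls $\mathbf T$ and $\mathbf T^*$.

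Next use $|\eta_1-\eta_2|\le|\eta_1|+|\eta_2|$ in (4.1), and apply the multiplier bound in $q_1$ or $q_2$, respectively. This gives
$$\|Df(z_1-z_2)\psi\|\le\Lambda(f)\big(\|J_1\psi\|+\|J_2\psi\|\big).\tag{5.7}$$
Hence $\|(\mathbf M\Theta)_n\|\lesssim N^{-1}n^2\Lambda(f)\|J_1\Theta_n\|$. ∎

**Kernel bounds.** For two-particle kernels, let $\eta=(\eta_1,\eta_2)$, let $\xi=(\xi_1,\xi_2)$ be Fourier dual to $(q_1,q_2)$, and put $\|\kappa\|_{(a)}=\|\langle\xi\rangle^a\langle\eta\rangle\kappa\|$. Then
$$\|\kappa[f]\|_{(0)}\lesssim\|\langle x\rangle^{-d}\nabla f\|,\qquad\|\kappa[f]\|_{(-1)}\lesssim\|f\|.\tag{5.8}$$
For the first bound, use (4.1) and absorb all polynomial weights into the two factors $\varphi$. For the second, write the gradient in (4.1) as $\nabla_{q_1}$ and move it outside the product by the Leibniz rule. The same bounds hold for $\partial_t\kappa[f]$, by Lemma 5(3).

## 6. Proof of Theorem 3

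We may assume that $N$ is large. Put
$$\ell=N^{-1/(100d)},\qquad L=\ell^{-2d-2}\le N^{1/25}.$$
Take $s=d$ in case (a), and $s=9/10$ in case (b).

Suppose $\Theta(t)$ is $C^1$ with values in Schwartz kernels. Then $H_N\Theta$ and $H_N\Theta^*$ are Hilbert–Schmidt, and $e^{itH_N/\hbar}\Theta e^{-itH_N/\hbar}$ is $C^1$ in Hilbert–Schmidt norm. Differentiating its product with its adjoint gives
$$\sup_{t\le T}\|\Gamma_N-\Theta\Theta^*\|_{\rm tr}\le\|\Gamma_N(0)-\Theta(0)\Theta(0)^*\|_{\rm tr}+2\int_0^T\big\|\big((\partial_t+i\mathbf h+i\mathbf W[w])\Theta\big)\Theta^*\big\|_{\rm tr}\,dt.\tag{6.1}$$
We will therefore need no regularity estimate on the true $N$-body state.

### Step 1: a finite-dimensional trial state

Let $\mathcal A=(-\Delta_z+|z|^2)^{d+1}$, whose form norm is equivalent to the $\Sigma^{d+1}$ norm. Restrict its form to $\varphi_0^\perp$. The resulting operator has compact resolvent. Its eigenfunctions solve $\mathcal A\psi=E\psi+c\varphi_0$ and are therefore Schwartz.

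Let $P_0$ project onto the span of $\varphi_0$ and the eigenfunctions with $E\le L^2$. Put $P=u_tP_0u_t^*$, which commutes with $Q$. By Lemma 5(3),
$$\|JP\psi\|\lesssim L\|\psi\|,\qquad\|(1-P)\psi\|\lesssim L^{-1}\|\psi\|_{\Sigma^{d+1}}.\tag{6.2}$$

Let $\kappa_P=(P^{\otimes2}\kappa^+[w^\ell],\,P\kappa^-[w^\ell]P)$. Since $\|\partial^\alpha\nabla w^\ell\|_\infty\lesssim\ell^{-d-|\alpha|}$, we have $\|\kappa[w^\ell]\|_{\Sigma^{d+1}}\lesssim\ell^{-2d-1}$. Thus
$$\|\kappa[w^\ell]-\kappa_P\|\lesssim\ell.\tag{6.3}$$
By (5.8), $\|\kappa_P\|\lesssim1$ in case (a), and $\|\kappa_P\|\lesssim\sqrt{\log N}$ in case (b).

Define $\Xi$ by
$$i\partial_t\Xi=\big(\mathbf h+\mathbf B(\kappa_P)\big)\Xi,\qquad\Xi(0)=\varphi_0^{\otimes N}.$$
After conjugation by $u_t^{\otimes N}$, this is an ODE with self-adjoint generator on the symmetric part of $(\operatorname{Ran}P_0)^{\otimes N}$. So $\Xi$ is normalized, is $C^1$ with Schwartz values, and satisfies $\Xi_n\in(\operatorname{Ran}P)^{\otimes n}$. Also $\Xi(0)\Xi(0)^*=\Gamma_N(0)$.

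Only $\mathbf C+\mathbf C^*$ changes $n$, so (5.3) gives
$$\frac d{dt}\langle\Xi,(\mathcal N+1)^6\Xi\rangle\lesssim\|\kappa_P\|\langle\Xi,(\mathcal N+1)^6\Xi\rangle.$$
Consequently
$$Z:=\sup_{t\le T}\|(\mathcal N+1)^3\Xi\|\le\begin{cases}C&\text{in case (a)},\\e^{C\sqrt{\log N}}&\text{in case (b)},\end{cases}\qquad\|\Xi\|_*\lesssim LZ.\tag{6.4}$$
By (5.2), the $k$-particle marginal of $\Xi\Xi^*$ is within $3Z\sqrt{k/N}$ of $\gamma_t^{\otimes k}$. It remains to bound $\|\Gamma_N-\Xi\Xi^*\|_{\rm tr}$.

### Step 2: case (a)

Sobolev's inequality on unit cubes gives $\Lambda(w)\lesssim\|\nabla w\|_{L^2_{ul}}$. Moreover,
$$(\partial_t+i\mathbf h+i\mathbf W[w])\Xi=i\mathbf B(\kappa[w]-\kappa_P)\Xi+i\mathbf R[w]\Xi.$$
By (5.4), (5.8), (6.3), (6.4) and Lemma 6, its norm is at most
$$C\big(\|\langle x\rangle^{-d}\nabla(w-w^\ell)\|+\ell+N^{-1/2}L\big).$$
Since $N^{-1/2}L\le\ell$, estimate (6.1) with $\Theta=\Xi$ proves (a).

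### Step 3: a corrector in case (b)

By scaling and Newton's theorem,
$$f_\lambda:=w^{\lambda/2}-w^\lambda=f_1(\cdot/\lambda),$$
where $f_1$ is smooth and supported in the closed unit disc. Let $\lambda$ range over the numbers $2^{-j}\ell$, $j\ge0$, and choose one such number $r\in[N^{-4}/2,N^{-4}]$. Then
$$w^r-w^\ell=\sum_{r<\lambda\le\ell}f_\lambda,\qquad w-w^r=\sum_{\lambda\le r}f_\lambda\quad\text{in }L^2.$$
Since $H^{9/10}(\mathbb R^2)\subset L^{20}$, Hölder's inequality gives, for every disc $\mathcal B$ of radius $R$,
$$\|1_{\mathcal B}\psi\|\lesssim R^{9/10}\|\psi\|_{H^{9/10}}.\tag{6.5}$$
Hence $\Lambda(f_\lambda)\lesssim\lambda^{-1/10}$, and $\Lambda(w^r)\lesssim\ell^{-1}+r^{-1/10}\lesssim N^{2/5}$.

The kernel $\sigma=\kappa[w^r-w^\ell]$ need not be small in $L^2$, but it is small in a negative norm. Indeed, (5.8) gives $\|\kappa[f_\lambda]\|_{(0)}\lesssim1$ and $\|\kappa[f_\lambda]\|_{(-1)}\lesssim\lambda$. Interpolating and summing,
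$$\|\sigma\|_{(-1/50)}+\|\partial_t\sigma\|_{(-1/50)}\lesssim\ell^{1/50}.\tag{6.6}$$

Let $v=(v_1,v_2)$ be Fourier dual to $\eta$, and put $\xi^\pm=(\xi_1,\pm\xi_2)$. Then $K_1\pm K_2$ has symbol $\xi^\pm\cdot v$. Define Schwartz kernels $g^\pm$ by
$$\hat g^\pm=\frac{\hat\sigma^\pm}{\nu+i\xi^\pm\cdot v},\qquad\nu=\langle\xi\rangle^{24/25}.$$
The kernel $g^+$ is symmetric. The multiplier and its $v$-gradient are bounded by $\langle\xi\rangle/\nu^2=\langle\xi\rangle^{-23/25}$. Since $9/10-23/25=-1/50$, estimate (6.6) gives
$$\|g\|_{(9/10)}+\|\partial_tg\|_{(9/10)}\lesssim\ell^{1/50}.\tag{6.7}$$

For $|\xi|\ge1$, apply the one-dimensional Sobolev inequality in $v$ along the direction $\xi^\pm$:
$$\int|\nu\hat g^\pm|^2dv\lesssim\|\hat\sigma^\pm(\xi,\cdot)\|_{H^1_v}^2\int_{\mathbb R}\frac{\nu^2\,d\tau}{\nu^2+|\xi|^2\tau^2}\lesssim\langle\xi\rangle^{-1/25}\|\hat\sigma^\pm(\xi,\cdot)\|_{H_v^1}^2.$$
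For $|\xi|\le1$, the final bound follows from $|\nu\hat g|\le|\hat\sigma|$. Therefore $\|\nu g\|\lesssim\|\sigma\|_{(-1/50)}$.

By construction,
$$\sigma^\pm-(\mathcal Dg)^\pm=\nu g^\pm-\partial_tg^\pm-i\big(DV(z_1)\pm DV(z_2)\big)g^\pm.$$
Since $|DV(z_j)|\lesssim|\eta_j|$, we conclude that
$$\|\sigma-\mathcal Dg\|\lesssim\ell^{1/50}.\tag{6.8}$$

Now set
$$\Theta=\Xi-i\mathbf B(g)\Xi.$$
Then
$$\|\Theta-\Xi\|\lesssim\ell^{1/50}Z,\qquad\|\Theta\|_*\lesssim LZ.\tag{6.9}$$
The first bound is (5.4). For the second, write out the components of $\mathbf B(g)\Xi$. Their combinatorial coefficients are $O(n+1)$. In each term, $J_1$ acts either on a variable of $\Xi_n$ or on a variable of $g$. The former costs $CL$ by (6.2). The latter is controlled by (6.7) and $\|JQ\psi\|\lesssim\|J\psi\|$. Thus $\|\mathbf B(g)\Xi\|_*\lesssim L\|g\|_{(9/10)}Z$.

By (5.5),
$$\begin{aligned}(\partial_t+i\mathbf h+i\mathbf W[w^r])\Theta={}&i\mathbf B\big(\kappa[w^\ell]-\kappa_P+\sigma-\mathcal Dg\big)\Xi\\&+\big(\mathbf B(\kappa[w^r])\mathbf B(g)-\mathbf B(g)\mathbf B(\kappa_P)\big)\Xi+i\mathbf R[w^r]\Theta.\end{aligned}$$
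For the first term, use (5.4), (6.3) and (6.8). For the second, use (5.4) twice, (6.7) and $\|\kappa[w^r]\|\lesssim\sqrt{\log N}$. For the third, use Lemma 6 and (6.9). The result is
$$\|(\partial_t+i\mathbf h+i\mathbf W[w^r])\Theta\|\lesssim Z\big(\ell^{1/50}\sqrt{\log N}+N^{-1/10}L\big).\tag{6.10}$$

### Step 4: scales below $r$

These scales are estimated in trace norm, where the second factor $\Theta^*$ supplies additional smallness. Let
$$X_\lambda=Df_\lambda(z_1-z_2)\Theta=\hbar^{-1}[f_\lambda(x_1-x_2),\Theta].$$
Let $\chi$ be the projection onto configurations in which particles $1$ and $2$ are within distance $2\sqrt\lambda$. Then
$$\|X_\lambda\Theta^*\|_{\rm tr}\le\|X_\lambda\|\,\|\Theta\chi\|+\|X_\lambda(1-\chi)\|\,\|\Theta\|.$$
By (5.7), $\|X_\lambda\|\lesssim\lambda^{-1/10}\|J_1\Theta\|$.

The kernel variables are $x_i=q_i+\hbar\eta_i/2$ and $y_i=q_i-\hbar\eta_i/2$. Right multiplication by $\chi$ imposes $|y_1-y_2|\le2\sqrt\lambda$. With the other variables fixed, this restricts $q_1$ to a disc. So (6.5) gives $\|\Theta\chi\|\lesssim\lambda^{9/20}\|J_1\Theta\|$.

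Finally, $X_\lambda(1-\chi)=\hbar^{-1}f_\lambda(x_1-x_2)\Theta(1-\chi)$. On the support of this kernel,
$$\hbar|\eta_1-\eta_2|\ge|y_1-y_2|-|x_1-x_2|\ge\sqrt\lambda.$$
We may therefore bound $\hbar^{-1}$ by $\lambda^{-1/2}(|\eta_1|+|\eta_2|)$. By (6.5) and symmetry, $\|X_\lambda(1-\chi)\|\lesssim\lambda^{2/5}\|J_1\Theta\|$. Altogether,
$$\|X_\lambda\Theta^*\|_{\rm tr}\lesssim\lambda^{7/20}\|J_1\Theta\|^2.$$

The one-body terms satisfy $|D(f_\lambda*\rho)(z)|\lesssim\lambda|\eta|$, because $\rho$ is bounded and $\|\nabla f_\lambda\|_{L^1}\lesssim\lambda$. Summing over particles and over $\lambda\le r$ gives
$$\|(\mathbf W[w-w^r]\Theta)\Theta^*\|_{\rm tr}\lesssim Nr^{7/20}\|\Theta\|_*^2\lesssim N^{-2/5}L^2Z^2.\tag{6.11}$$

Insert (6.9)–(6.11) into (6.1). Since $\ell=N^{-1/200}$, $L\le N^{1/25}$ and $Z=N^{o(1)}$, we obtain $\|\Gamma_N-\Xi\Xi^*\|_{\rm tr}\lesssim N^{-c}$ for every $c<10^{-4}$. This proves (b). ∎

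## 7. Proof of Theorem 4

We first check that, for $w=\pm1/|x|$ in $\mathbb R^3$,
$$G_w\lesssim\hbar^{-1},\qquad\|\kappa^+[w]\|^2\lesssim\hbar^{-1},\qquad\|\kappa^+[w]\|_{\rm op}\lesssim1.\tag{7.1}$$
The first bound holds because $w^2*\rho$ is bounded. The second follows from (R) and the scaling identity
$$\int_{\mathbb R^3}\big(|q+a|^{-1}-|q|^{-1}\big)^2dq=C|a|.$$
The third is the Schur test, since (4.1) and $\nabla w\in L^1_{ul}$ give $\int|\kappa^+(z,z')|dz'\lesssim\langle\eta\rangle|\varphi(z)|\lesssim1$.

Consider the exact purification $\Psi=e^{-itH_N/\hbar}S_0^{\otimes N}e^{itH_N/\hbar}$, so that $\Gamma_N=\Psi\Psi^*$. Since $H_N$ has domain $H^2$, $\Psi$ is an $H^2$ solution of $i\partial_t\Psi=(\mathbf h+\mathbf W[w])\Psi$. This justifies the differentiation below.

For the creation operator $a^*(\psi)\Psi_n=\sqrt{n+1}\operatorname{Sym}(\Psi_n\otimes\psi)$, the canonical commutation relations give
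$$\int\|a^*(\kappa^+(\cdot,z))\Psi_n\|^2dz\le\big(\|\kappa^+\|^2+n\|\kappa^+\|_{\rm op}^2\big)\|\Psi_n\|^2.$$
By (5.3), Cauchy–Schwarz in the last variable, and (7.1),
$$|\langle\Psi_{n+2},(\mathbf C\Psi)_{n+2}\rangle|\lesssim(n+\hbar^{-1})\|\Psi_n\|\,\|\Psi_{n+2}\|.\tag{7.2}$$
Put $R=N\hbar^2$. For $n<R$ we have $(n+1)^{3/2}/(\sqrt N\hbar)\lesssim n+\hbar^{-1}$. Thus (5.6) and (7.1) give
$$|\langle\Psi_{n+1},(\mathbf T\Psi)_{n+1}\rangle|\lesssim(n+\hbar^{-1})\|\Psi_n\|\,\|\Psi_{n+1}\|\qquad(n<R).\tag{7.3}$$

Let $\mathcal N_R=\min\{\mathcal N,R\}$ and $Y=e^{\theta(t)\mathcal N_R}$, with $0<\theta\le1$. Write $\langle\cdot\rangle$ for expectation in $\Psi$.

Only $\mathbf C$, $\mathbf T$ and their adjoints change $n$. The increments $Y(n+1)-Y(n)$ and $Y(n+2)-Y(n)$ vanish for $n\ge R$, and are at most $C\theta Y(n)$ otherwise. By (7.2), (7.3) and the monotonicity of $Y$, there is $C_0\ge1$ such that
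$$\frac d{dt}\langle Y\rangle\le(\theta'+C_0\theta)\langle\mathcal N_RY\rangle+C_0\hbar^{-1}\langle Y\rangle.$$
Choose $\theta=e^{-C_0t}$. Since $\langle Y\rangle=1$ initially, we get $\langle Y\rangle\le e^{C_0t/\hbar}$.

Now $\mathcal N\le\mathcal N_R+N1_{\mathcal N\ge R}$. Jensen's and Markov's inequalities give
$$\frac{\langle\mathcal N\rangle}{N}\le\frac{C_0te^{C_0t}}{N\hbar}+\exp\Big(\frac{C_0t}{\hbar}-e^{-C_0t}N\hbar^2\Big).$$
If $t\le N\hbar^3/(2C_0e^{C_0T})$, the last exponent is at most $-e^{-C_0T}N\hbar^2/2$. Estimate (5.2) completes the proof. ∎
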